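\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conclusion}[theorem]{Conclusion}

\newcommand{\rest}{{\restriction}}
\newcommand{\vtl}{\vartriangleleft}
\newcommand{\cf}{{\rm cf}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\gr}{{\mathfrak r}}
\newcommand{\gu}{{\mathfrak u}}
\newcommand{\gw}{{\mathfrak w}}
\newcommand{\gd}{{\mathfrak d}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
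\newcommand{\bbB}{{\mathbb B}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bV}{{\bf V}}
\newcommand{\bL}{{\bf L}}

\begin{document}

\title[No small ultrafilters on a successor
$\lambda=\lambda^{<\lambda}$]{There are no small ultrafilters on a
successor cardinal $\lambda=\lambda^{<\lambda}$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Ros{\l}anowski and Shelah developed iterations of $({<}\lambda)$--complete
forcing notions as a tool for separating cardinal characteristics of
${}^\lambda\lambda$. We show that one of the main hoped-for separations is
impossible: if $\lambda=\lambda^{<\lambda}$ is a successor cardinal, then
the reaping number and the ultrafilter number at $\lambda$ are equal to
$2^\lambda$. In particular, Kunen's question whether a uniform ultrafilter
on $\omega_1$ can be generated by fewer than $2^{\aleph_1}$ sets has a
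negative answer under CH. It is enough to assume that
$2^{\aleph_0}\leq\aleph_2$, or that
$2^{\aleph_0}<\min(2^{\aleph_1},\aleph_{\omega_1})$. We also show that every
regular ultrafilter on an uncountable $\lambda=\lambda^{<\lambda}$ has
character $2^\lambda$.
\end{abstract}

\maketitle

\section{Introduction}
Countable support iterations of the Sacks forcing and of the Miller forcing
give ultrafilters on $\omega$ generated by fewer than $2^{\aleph_0}$ sets
(Baumgartner and Laver \cite{BaLa79}, Blass and Shelah \cite{BlSh89}). Both
forcings have $({<}\lambda)$--complete versions for an uncountable
$\lambda=\lambda^{<\lambda}$. Kanamori \cite{Ka80} iterated the first of
them, and Ros{\l}anowski and Shelah \cite{RoSh:942} proved a
$\lambda$--support iteration theorem which covers both when $\lambda$ is
inaccessible. Such theorems are meant to do for the cardinal characteristics
at $\lambda$ what proper forcing did for those of the continuum, and
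ultrafilters have been among the intended applications. For example, in
\cite{RoSh:890} a $\lambda$--support iteration produces an ultrafilter on an
inaccessible $\lambda$ with a generating system of size less than
$2^\lambda$. The members of that system are filters rather than sets, so the
result does not bound the ultrafilter number $\gu_\lambda$.

Whether $\gu_\lambda$ can be less than $2^\lambda$ is a much older problem.
Kunen asked in the 1970s if $\gu_{\omega_1}<2^{\aleph_1}$ is consistent (see
\cite{BFFM17, RaSh20}). The inequality $\gu_\lambda<2^\lambda$ is consistent
for a supercompact $\lambda$, by a method of D\v{z}amonja and Shelah
\cite{DzSh03}; see Garti and Shelah \cite{GaSh14} and Brooke-Taylor,
Fischer, Friedman and Montoya \cite{BFFM17}. Ben-Neria and Garti
\cite{BNGa20} made the reaping number $\gr_\lambda\leq\gu_\lambda$ small at
an inaccessible from weaker hypotheses. Raghavan and Shelah \cite{RaSh20}
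reached $\lambda=2^{\aleph_0}$ and the successor cardinal
$\lambda=\aleph_{\omega+1}$, by making the power set of a smaller cardinal
very large. In the other direction, they proved in \cite{RaSh19} that
$\gd_\lambda\leq\gr_\lambda$ for regular $\lambda>\beth_\omega$. We know of
no earlier result excluding $\gu_\lambda<2^\lambda$ for a successor
$\lambda=\lambda^{<\lambda}$, even for $\lambda=\omega_1$.

Here we settle this case in ZFC. We prove that
\[\gr_\lambda=\gu_\lambda=2^\lambda\qquad\mbox{for every successor cardinal }
\lambda=\lambda^{<\lambda}\]
(Theorem \ref{allsucc}). So {\em CH implies that every uniform ultrafilter
on $\omega_1$ has character $2^{\aleph_1}$}. At successors of regular
cardinals we get a formula which needs much less cardinal arithmetic (Theorem
\ref{formula}). For $\omega_1$ it says that
\[2^{\aleph_1}=\max(\gr_{\omega_1},2^{\aleph_0})\qquad\mbox{whenever }
2^{\aleph_0}<\aleph_{\omega_1}.\]
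At inaccessible cardinals $\gu_\lambda<2^\lambda$ is possible, but we show
that a witnessing ultrafilter cannot be regular (Theorem \ref{regular}).
Consequently no iteration of $({<}\lambda)$--complete forcing notions gives
$\gu_\lambda<2^\lambda$ at a successor $\lambda=\lambda^{<\lambda}$,
whatever its support and whatever notion of properness is used. Over $\bL$,
no such iteration preserving $\lambda^+$ gives it at any uncountable regular
$\lambda$ (Corollary \ref{iterations}).

The proofs for $\lambda=\mu^+$ have two steps. First, if $2^\lambda$ is large
compared with a given family of subsets of $\lambda$, then some
$f:\lambda\longrightarrow\mu$ is unbounded on all members of the family.
This step adapts counting arguments of Benda and Ketonen \cite{BeKe74} and of
Jech and Prikry \cite{JePr84}. Our assumptions on $2^{\aleph_0}$ are those
under which \cite{JePr84} shows that the cofinality of ${}^{\omega_1}\omega$
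is $2^{\aleph_1}$. The second step is the new one: from such unbounded
functions we obtain a set splitting all members of the family.

We do not answer Kunen's question outright. What remains is the case where
$2^{\aleph_0}\geq\aleph_3$ and either $2^{\aleph_0}=2^{\aleph_1}$ or
$2^{\aleph_0}\geq\aleph_{\omega_1}$.

Section 2 treats successors of regular cardinals and contains the results on
$\omega_1$. Section 3 gives a second splitting construction, which handles
successors of singular cardinals and regular ultrafilters. Section 4 shows
that the term $2^{\aleph_0}$ in our formula is needed, and that a ccc
extension of a model of CH cannot satisfy
$\gu_{\omega_1}=\aleph_2<2^{\aleph_1}$.

\subsection{Notation}
We use standard set theoretic notation, with the following conventions.
\begin{enumerate}
\item $\kappa,\lambda,\mu,\sigma,\theta$ are infinite cardinals, and
  {\bf $\lambda$ is always regular and uncountable}. We assume
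  $\lambda^{<\lambda}=\lambda$ only where we say so. For $\lambda=\mu^+$
  this equality means $2^\mu=\lambda$. The $\lambda$--th cardinal successor
  of $\lambda$ is $\lambda^{+\lambda}$; thus
  $\omega_1^{+\omega_1}=\aleph_{\omega_1}$.
\item $f[X]$ is the image of $X$ under $f$. For an ordinal $\alpha$, the set
  $X\setminus\alpha$ consists of the members of $X$ that are $\geq\alpha$.
  Also $\sup\emptyset=0$.
\item For sequences, $s\vtl t$ means that $s$ is a proper initial segment of
  $t$. Two sequences are {\em comparable\/} if they are equal or one is an
  initial segment of the other. A {\em tree\/} is a set
  $T\subseteq{}^{<\lambda}2$ closed under initial segments, and
  $\lim_\lambda(T)$ is the set of all $b\in{}^\lambda2$ such that
  $b\rest\delta\in T$ for every $\delta<\lambda$.
\item $\chi$ is a large enough regular cardinal. A {\em model\/} is an
  elementary submodel $N$ of $(\cH(\chi),\in)$ with $\lambda+1\subseteq N$.
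\end{enumerate}

\subsection{Background on reaping families and ultrafilters}

\begin{definition}
\begin{enumerate}
\item A set $X\subseteq\lambda$ {\em decides\/} a set $A\subseteq\lambda$ if
  $X\subseteq A$ or $X\cap A=\emptyset$. A family
  $\cR\subseteq[\lambda]^\lambda$ is {\em reaping\/} if every subset of
  $\lambda$ is decided by a member of $\cR$. The {\em reaping number\/}
  $\gr_\lambda$ is the least size of a reaping family.
\item An ultrafilter $U$ on $\lambda$ is {\em uniform\/} if
  $U\subseteq[\lambda]^\lambda$. Its {\em character\/} $\ch(U)$ is the least
  size of a base of $U$. The {\em ultrafilter number\/} $\gu_\lambda$ is the
  least character of a uniform ultrafilter on $\lambda$.
\item $U$ is {\em $(\kappa,\lambda)$--regular\/} if there are $X_\nu\in U$
  (for $\nu<\lambda$) such that each $\delta<\lambda$ belongs to $X_\nu$ for
  fewer than $\kappa$ indices $\nu$. It is {\em regular\/} if it is
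  $(\omega,\lambda)$--regular.
\end{enumerate}
\end{definition}

A base of a uniform ultrafilter is a reaping family, and a diagonalization
shows that no family of size $\lambda$ is reaping. Hence
\[\lambda^+\leq\gr_\lambda\leq\gu_\lambda\leq 2^\lambda.\]
These cardinals are often defined with inclusion modulo bounded sets. That
gives the same values, since closing a family under the operations $X\mapsto
X\setminus\alpha$ (for $\alpha<\lambda$) multiplies its size by at most
$\lambda$.

\section{Wild functions and reaping}
In this section $\lambda=\mu^+$, and we fix a sequence $\bar{e}=\langle
e_\delta:\delta<\lambda\rangle$ of surjections
$e_\delta:\mu\longrightarrow\delta+1$. We introduce an auxiliary cardinal
$\gw_\lambda$ and compare it first with $2^\lambda$ and then with
$\gr_\lambda$. Regularity of $\mu$ is not needed until Theorem \ref{main}.

\begin{definition}
\begin{enumerate}
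\item A function $f:\lambda\longrightarrow\mu$ is {\em wild over\/} a set
  $\cS$ if $f[X]$ is unbounded in $\mu$ for every
  $X\in\cS\cap[\lambda]^\lambda$.
\item $\gw_\lambda$ is the least size of a family
  $\cS\subseteq[\lambda]^\lambda$ over which no function is wild.
\end{enumerate}
\end{definition}

Every function from $\lambda$ to $\mu$ is constant on a set of size
$\lambda$. So $\gw_\lambda$ is well defined and $\gw_\lambda\leq2^\lambda$.

\begin{observation}
\label{beat}
Let $f$ be wild over a model $N$. Suppose that $X\in N\cap[\lambda]^\lambda$
and that $g:X\longrightarrow\mu$ belongs to $N$. Then the set $\{\delta\in X:
g(\delta)<f(\delta)\}$ has size $\lambda$.
\end{observation}

\begin{proof}
For some $i<\mu$ the set $X'=\{\delta\in X:g(\delta)=i\}$ has size
$\lambda$. For every $\alpha<\lambda$ we have $X'\setminus\alpha\in N$, so
$f$ takes a value above $i$ on $X'\setminus\alpha$.
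\end{proof}

\begin{lemma}
\label{branches}
$\gw_\lambda>\lambda$, and $|\lim_\lambda(T)|\leq\gw_\lambda$ for every tree
$T$ of size at most $\lambda$.
\end{lemma}

\begin{proof}
Fix $\cS\subseteq[\lambda]^\lambda$ of size $\gw_\lambda$ such that each
$f:\lambda\longrightarrow\mu$ is bounded on some member of $\cS$. For
$X\in\cS$ and $\alpha<\lambda$ let
\[h_X(\alpha)=\min\{\beta<\lambda:|X\cap[\alpha,\beta)|=\mu\}.\]

\begin{claim}
\label{dom}
For every $F:\lambda\longrightarrow\lambda$ there is $X\in\cS$ such that
$F(\alpha)<h_X(\alpha)$ for all $\alpha<\lambda$.
\end{claim}

\begin{proof}[Proof of the Claim]
The club $C=\{\gamma<\lambda:F[\gamma]\subseteq\gamma\}$ contains $0$. It
divides $\lambda$ into the intervals $[\gamma,\gamma')$ between its
consecutive members, and each of these has size at most $\mu$. Choose
$f:\lambda\longrightarrow\mu$ which is one-to-one on each interval, and
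choose $X\in\cS$ on which $f$ is bounded. Then $X$ has fewer than $\mu$
points in each interval. So if $\alpha\in[\gamma,\gamma')$, then
$F(\alpha)<\gamma'<h_X(\alpha)$.
\end{proof}

No $\lambda$ functions dominate all members of ${}^\lambda\lambda$, so
$\gw_\lambda>\lambda$. Let $\langle t_\xi:\xi<\lambda\rangle$ list $T$, which
we may assume is not empty. Given $b\in\lim_\lambda(T)$, let $F_b(\delta)$
be the least $\xi$ with $t_\xi=b\rest\delta$. By Claim \ref{dom} there is
$X\in\cS$ such that $F_b(\delta)<h_X(\delta)$ for all $\delta$. Hence there
is $f_b:\lambda\longrightarrow\mu$ with
\[F_b(\delta)=e_{h_X(\delta)}\big(f_b(\delta)\big)\qquad\mbox{for all }
\delta<\lambda.\]
Choose $Y\in\cS$ and $i<\mu$ such that $f_b[Y]\subseteq i$. Then $b$ belongs
to the set
\[B(X,Y,i)=\big\{c\in{}^\lambda2:(\forall\delta\in Y)\big(\exists\xi\in
e_{h_X(\delta)}[i]\big)(c\rest\delta=t_\xi)\big\}.\]
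This set has fewer than $\mu$ elements. Indeed, $\mu$ distinct elements
would have pairwise distinct restrictions to some $\delta\in Y$, while at
most $|i|$ restrictions are available. There are $\gw_\lambda$ triples
$(X,Y,i)$, so $|\lim_\lambda(T)|\leq\gw_\lambda\cdot\mu=\gw_\lambda$.
\end{proof}

\begin{proposition}
\label{count}
If $2^\mu<\lambda^{+\lambda}$, then $2^\lambda=\max(\gw_\lambda,2^\mu)$.
\end{proposition}

\begin{proof}
We first recall a standard fact.
\begin{enumerate}
\item[$(\circledast)$] If $\lambda\leq\kappa<\lambda^{+\lambda}$, then there
  is $\cW\subseteq[\kappa]^\lambda$ of size at most $\kappa$ such that every
  $x\in[\kappa]^\lambda$ meets some member of $\cW$ in $\lambda$ points.
\end{enumerate}
This goes by induction on $\kappa$. For $\kappa=\lambda$ take
$\cW=\{\lambda\}$. If $\lambda<\kappa<\lambda^{+\lambda}$, then
$\cf(\kappa)\neq\lambda$. So every $x\in[\kappa]^\lambda$ satisfies
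$|x\cap\beta|=\lambda$ for some $\beta\in[\lambda,\kappa)$. Each such $\beta$
carries a suitable family, copied from $|\beta|$, and we let $\cW$ be the
union of these families.

The set ${}^{<\lambda}2$ has size $2^\mu$, so $(\circledast)$ gives a
corresponding family $\cW$ of subsets of ${}^{<\lambda}2$. For $W\in\cW$ let
$T_W$ be the closure of $W$ under initial segments. It is a tree of size
$\lambda$. For every $b\in{}^\lambda2$ some $W\in\cW$ contains $\lambda$
initial segments of $b$, and then $b\in\lim_\lambda(T_W)$. By Lemma
\ref{branches}, $2^\lambda\leq2^\mu\cdot\gw_\lambda$. The other inequality is
clear.
\end{proof}

The next theorem makes no assumption on cardinal arithmetic. Its proof uses
three wild functions, each wild over the preceding ones. At a point $\delta$,
the first selects a small set of coordinates and the other two provide
thresholds.

\begin{theorem}
\label{main}
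If $\mu$ is regular and $\lambda=\mu^+$, then
$\gw_\lambda\leq\max(\gr_\lambda,2^\mu)$.
\end{theorem}

\begin{proof}
Let $\theta=\max(\gr_\lambda,2^\mu)$ and assume that $\theta<\gw_\lambda$.
Then there is a wild function over every set of size $\theta$. Fix a reaping
family $\cR$ of size $\gr_\lambda$. Since $|\cH(\lambda)|=2^\mu$, we may
choose models $N_0\subseteq N_1\subseteq N_2$ of size $\theta$ and functions
$f_0,f_1,f_2:\lambda\longrightarrow\mu$ so that
\begin{enumerate}
\item[$(*)_1$] $\cR\cup\cH(\lambda)\cup\{\bar{e}\}\subseteq N_0$, $f_0\in
  N_1$ and $f_1\in N_2$,
\item[$(*)_2$] $f_\ell$ is wild over $N_\ell$, for $\ell=0,1,2$.
\end{enumerate}
For $\delta<\lambda$ put $s_\delta=\{e_\delta(i):i<f_0(\delta)\}$, so
$|s_\delta|<\mu$. For each $b\in{}^\lambda\mu$ define $A_b\subseteq\lambda$
as follows.
\begin{enumerate}
\item[$(*)_3$] $\delta\in A_b$ if and only if there is $\nu\in s_\delta$ with
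  $b(\nu)\geq f_1(\delta)$, and the least such $\nu$ satisfies
  $b(\nu)<f_2(\delta)$.
\end{enumerate}
For $X\in\cR$ let
\[Z^0_X=\{b\in{}^\lambda\mu:X\cap A_b=\emptyset\}\quad\mbox{ and }\quad
Z^1_X=\{b\in{}^\lambda\mu:X\subseteq A_b\}.\]
As $\cR$ is reaping, these sets cover ${}^\lambda\mu$.

\begin{claim}
\label{bounded}
If $X\in\cR$, $k<2$ and $\nu<\lambda$, then $\{b(\nu):b\in Z^k_X\}$ is
bounded in $\mu$.
\end{claim}

\begin{proof}[Proof of the Claim]
Write $Z=Z^k_X$. Suppose that the claim fails for $Z$, and let $\nu_0$ be the
least ordinal at which it fails. Put
\[a=\{b(\nu_0):b\in Z\}\quad\mbox{ and }\quad h(\nu)=\sup\{b(\nu):b\in Z\}
\ \mbox{ for }\nu<\nu_0.\]
Thus $a$ is unbounded in $\mu$ and $h:\nu_0\longrightarrow\mu$. The set $Z$
depends on $f_0,f_1,f_2$, but $a$ and $h$ belong to $\cH(\lambda)$ and hence
to $N_0$. We now shrink $X$ three times, using Observation \ref{beat}.

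For $\delta\in X\setminus\nu_0$ let $g_0(\delta)$ be the least $i$ with
$e_\delta(i)=\nu_0$. Then $g_0\in N_0$, so the set
\[X_0=\{\delta\in X\setminus\nu_0:g_0(\delta)<f_0(\delta)\}\]
has size $\lambda$. It belongs to $N_1$.

For $\delta\in X_0$ let $g_1(\delta)=\sup\{h(\nu):\nu\in
s_\delta\cap\nu_0\}$. This ordinal is below $\mu$, because $\mu$ is regular
and $|s_\delta|<\mu$. We have $g_1\in N_1$, so the set
\[X_1=\{\delta\in X_0:g_1(\delta)<f_1(\delta)\}\]
has size $\lambda$. It belongs to $N_2$.

For $\delta\in X_1$ let $g_2(\delta)=\min(a\setminus f_1(\delta))$. Then
$g_2\in N_2$, so we may fix $\delta\in X_1$ with $g_2(\delta)<f_2(\delta)$.
For this $\delta$ we have:
\begin{enumerate}
\item[$(*)_4$] $\delta\in X$ and $\nu_0\in s_\delta$,
\item[$(*)_5$] $b(\nu)<f_1(\delta)$ whenever $b\in Z$ and $\nu\in
  s_\delta\cap\nu_0$,
\item[$(*)_6$] $g_2(\delta)\in a$ and $f_1(\delta)\leq
  g_2(\delta)<f_2(\delta)$.
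\end{enumerate}
Choose $b,b'\in Z$ with $b(\nu_0)=g_2(\delta)$ and $b'(\nu_0)\geq
f_2(\delta)$; the second choice is possible because $a$ is unbounded. By
$(*)_4$--$(*)_6$, for both $b$ and $b'$ the least $\nu$ mentioned in $(*)_3$
is $\nu_0$. Hence $\delta\in A_b$ and $\delta\notin A_{b'}$. As $\delta\in
X$, the functions $b$ and $b'$ cannot both lie in $Z^k_X$, a contradiction.
\end{proof}

By Claim \ref{bounded}, for $X\in\cR$ and $k<2$ the formula
$H^k_X(\nu)=\sup\{b(\nu):b\in Z^k_X\}$ defines a function from $\lambda$ to
$\mu$. Choose $Y^k_X\in[\lambda]^\lambda$ on which $H^k_X$ is constant. Every
$b\in{}^\lambda\mu$ belongs to some $Z^k_X$, and then it is bounded on
$Y^k_X$. So no function is wild over $\{Y^k_X:X\in\cR\ \&\ k<2\}$. This family
has size at most $\theta$, contradicting $\theta<\gw_\lambda$.
\end{proof}

\begin{theorem}
\label{formula}
Assume that $\mu$ is regular, $\lambda=\mu^+$ and
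$2^\mu<\lambda^{+\lambda}$. Then
\[2^\lambda=\max(\gr_\lambda,2^\mu).\]
If in addition $2^\mu\leq\lambda^+$ or $2^\mu<2^\lambda$, then
$\gr_\lambda=\gu_\lambda=2^\lambda$.
\end{theorem}

\begin{proof}
The formula follows from Proposition \ref{count} and Theorem \ref{main}. For
the second assertion use $\lambda^+\leq\gr_\lambda\leq\gu_\lambda\leq
2^\lambda$.
\end{proof}

\begin{corollary}
\label{kunen}
Assume that $2^{\aleph_0}\leq\aleph_2$ or that
$2^{\aleph_0}<\min(2^{\aleph_1},\aleph_{\omega_1})$. Then
$\gr_{\omega_1}=2^{\aleph_1}$, and every uniform ultrafilter on $\omega_1$
has character $2^{\aleph_1}$.
\end{corollary}

\section{Cones and regular ultrafilters}
The supremum $g_1(\delta)$ in the previous proof need not be below $\mu$ when
$\mu$ is singular. If $\lambda^{<\lambda}=\lambda$, we can avoid it by
listing in advance all the small sets of nodes which have to be split. This
method does not require $\lambda$ to be a successor. We start by showing that
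a few large sets of nodes can be split at once, even if they lie on different
levels.

\begin{lemma}
\label{cones}
Let $\sigma$ be regular and $|I|<\sigma$. Suppose that for $\nu\in I$ we are
given an ordinal $\alpha_\nu$ and a set $a_\nu\subseteq{}^{\alpha_\nu}2$ of
size at least $\sigma$. Then there are $t^0_\nu,t^1_\nu\in a_\nu$ (for
$\nu\in I$) such that $t^k_\nu$ and $t^{k'}_{\nu'}$ are incomparable whenever
$(\nu,k)\neq(\nu',k')$.
\end{lemma}

\begin{proof}
We may assume that $|a_\nu|=\sigma$ for all $\nu$. Let
$L=\{\alpha_\nu:\nu\in I\}$. For $\nu\in I$ let $\beta_\nu\leq\alpha_\nu$ be
the least $\beta\in L$ such that $\{t\rest\beta:t\in a_\nu\}$ has size
$\sigma$. Since $\sigma$ is regular, the set
\[B=\{t\rest\beta:\nu\in I\ \&\ t\in a_\nu\ \&\ \beta\in L\cap\beta_\nu\}\]
has size less than $\sigma$. So we can choose $a'_\nu\subseteq a_\nu\setminus
B$ of size $\sigma$ on which the map $t\mapsto t\rest\beta_\nu$ is
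one-to-one. Then
\begin{enumerate}
\item[$(\boxdot)$] for all $\nu,\nu'\in I$, each $t\in a'_\nu$ is comparable
  with at most one member of $a'_{\nu'}$.
\end{enumerate}
To see this, suppose first that $\alpha_\nu\geq\beta_{\nu'}$. All members of
$a'_{\nu'}$ comparable with $t$ extend $t\rest\beta_{\nu'}$, so there is at
most one of them. If $\alpha_\nu<\beta_{\nu'}$, then the restrictions to
$\alpha_\nu$ of the members of $a'_{\nu'}$ belong to $B$. As $t\notin B$, none
of these members is comparable with $t$.

Now choose $t^k_\nu\in a'_\nu$ by recursion on a well ordering of $I\times2$.
By $(\boxdot)$, at each step the earlier choices exclude fewer than $\sigma$
candidates.
\end{proof}

\begin{proposition}
\label{split}
Assume $\lambda^{<\lambda}=\lambda$ and $\kappa<\lambda$. Let
$s_\delta\in[\lambda]^{<\kappa}$ for $\delta<\lambda$. Then there are sets
$A_b\subseteq\lambda$ (for $b\in{}^\lambda2$) with the following property.
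\begin{enumerate}
\item[$(\odot)$] If $X\subseteq\lambda$ and $\bigcup_{\delta\in
  X}s_\delta=\lambda$, then $X$ decides $A_b$ for fewer than $\kappa$
  indices $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
As $\lambda^{<\lambda}=\lambda$, there is a list $\langle
a_\nu:\nu<\lambda\rangle$ of all sets of size $\kappa$ which are contained in
${}^\alpha2$ for some $\alpha<\lambda$. For each $\delta<\lambda$ apply Lemma
\ref{cones} with $I=s_\delta$ and $\sigma=\max(\aleph_0,|s_\delta|^+)\leq
\kappa$. We get pairwise incomparable nodes
$t^0_{\delta,\nu},t^1_{\delta,\nu}\in a_\nu$ for $\nu\in s_\delta$. Put
\[A_b=\{\delta<\lambda:(\exists\nu\in s_\delta)(t^1_{\delta,\nu}\vtl b)\}.\]

Suppose that $X$ is a counterexample to $(\odot)$. Then there is
$Z\subseteq{}^\lambda2$ of size $\kappa$ such that either $X\subseteq A_b$ for
all $b\in Z$, or $X\cap A_b=\emptyset$ for all $b\in Z$. Since $\lambda$ is
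regular, the members of $Z$ have pairwise distinct restrictions to some
$\alpha<\lambda$. So $\{b\rest\alpha:b\in Z\}=a_\nu$ for some $\nu<\lambda$.
Pick $\delta\in X$ with $\nu\in s_\delta$, and pick $b_0,b_1\in Z$ with
$t^k_{\delta,\nu}\vtl b_k$ for $k<2$. Then $\delta\in A_{b_1}$. Also
$\delta\notin A_{b_0}$, because $t^0_{\delta,\nu}$ is incomparable with every
$t^1_{\delta,\nu'}$. This contradicts the choice of $Z$.
\end{proof}

\begin{theorem}
\label{allsucc}
If $\lambda=\lambda^{<\lambda}$ is a successor cardinal, then
$\gr_\lambda=\gu_\lambda=2^\lambda$.
\end{theorem}

\begin{proof}
Let $\lambda=\mu^+$ and let $\bar{e}$ be as in Section 2. The tree
${}^{<\lambda}2$ has size $\lambda$, so $\gw_\lambda=2^\lambda$ by Lemma
\ref{branches}. Suppose that $\cR$ is a reaping family of size less than
$2^\lambda$. Take a model $N\supseteq\cR\cup\{\bar{e}\}$ of size $|\cR|$ and
a function $f$ wild over $N$. Put $s_\delta=\{e_\delta(i):i<f(\delta)\}$, so
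$|s_\delta|<\mu$.

Let $X\in\cR$ and $\nu<\lambda$. The function sending $\delta\in
X\setminus\nu$ to the least $i$ with $e_\delta(i)=\nu$ belongs to $N$. By
Observation \ref{beat}, $\nu\in s_\delta$ for some $\delta\in X$. Thus
$\bigcup_{\delta\in X}s_\delta=\lambda$ for every $X\in\cR$.

Let $\langle A_b:b\in{}^\lambda2\rangle$ be given by Proposition \ref{split}
with $\kappa=\mu$. Each $A_b$ is decided by a member of $\cR$, and each member
of $\cR$ decides $A_b$ for fewer than $\mu$ indices $b$. Hence
$2^\lambda\leq|\cR|\cdot\mu<2^\lambda$, a contradiction.
\end{proof}

\begin{theorem}
\label{regular}
Assume $\lambda^{<\lambda}=\lambda$ and $\kappa<\lambda$. Let $U$ be a
uniform $(\kappa,\lambda)$--regular ultrafilter on $\lambda$. Then there are
$B_b\in U$ (for $b\in{}^\lambda2$) such that $\bigcap_{b\in Z}B_b\notin U$ for
every $Z\subseteq{}^\lambda2$ of size $\kappa$. Consequently
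$\ch(U)=2^\lambda$.
\end{theorem}

\begin{proof}
Let $\langle X_\nu:\nu<\lambda\rangle$ witness the regularity assumption, and
put $s_\delta=\{\nu<\lambda:\delta\in X_\nu\}$. Every $X\in U$ meets every
$X_\nu$, so $\bigcup_{\delta\in X}s_\delta=\lambda$. Take the sets $A_b$ from
Proposition \ref{split}, and let $B_b$ be whichever of $A_b$ and
$\lambda\setminus A_b$ belongs to $U$. By $(\odot)$, each $X\in U$ is included
in $B_b$ for fewer than $\kappa$ indices $b$. This proves the first
assertion. Applied to the members of a base of $U$, it gives
$2^\lambda\leq\ch(U)\cdot\kappa$.
\end{proof}

\begin{remark}
For $\kappa=\omega$, Theorem \ref{regular} says that every regular
ultrafilter on $\lambda=\lambda^{<\lambda}$ has the maximal cofinal (Tukey)
type $[2^\lambda]^{<\omega}$. Isbell \cite{Is65} constructed ultrafilters of
maximal type. Benhamou, Moore and Serafin \cite{BMS25} showed that ZFC does
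not decide whether all uniform ultrafilters on $\omega_1$ are of this type.
\end{remark}

We will use the following theorem of Donder \cite{Do88}, in which $K$ is the
Dodd--Jensen core model. {\em If there is no inner model with a measurable
cardinal, $\lambda$ is regular and uncountable, and $(\lambda^+)^K=\lambda^+$,
then every uniform ultrafilter on $\lambda$ is regular.}

\begin{corollary}
\label{strength}
Assume $\lambda^{<\lambda}=\lambda$ and $\gu_\lambda<2^\lambda$. Then
$\lambda$ is weakly inaccessible. Moreover, either there is an inner model
with a measurable cardinal, or $(\lambda^+)^K<\lambda^+$.
\end{corollary}

\begin{proof}
By Theorems \ref{allsucc} and \ref{regular} and Donder's theorem.
\end{proof}

\begin{corollary}
\label{iterations}
Assume $\lambda^{<\lambda}=\lambda$, and let $\bbP$ be a forcing notion which
adds no sequences of ordinals of length less than $\lambda$.
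\begin{enumerate}
\item If $\lambda$ is a successor cardinal, then $\bbP$ forces
  $\gr_\lambda=\gu_\lambda=2^\lambda$.
\item If $\bV=\bL$ and $\bbP$ preserves $\lambda^+$, then $\bbP$ forces
  $\gu_\lambda=2^\lambda$. In particular, this holds for all the iterations
  covered by \cite[Theorem 2.7]{RoSh:942}.
\end{enumerate}
In both cases, if $\bbP$ forces that $2^\lambda>|(2^\lambda)^\bV|$, then no
uniform ultrafilter on $\lambda$ from $\bV$ generates an ultrafilter in the
extension.
\end{corollary}

\begin{proof}
In the extension $\lambda$ is regular and $\lambda^{<\lambda}=\lambda$. If
$\lambda$ was a successor cardinal then it still is one, so (1) follows from
Theorem \ref{allsucc}. A set generic extension of $\bL$ has no inner model
with a measurable cardinal, and it satisfies $K=\bL$. So (2) follows from
Corollary \ref{strength}. Finally, a uniform ultrafilter generated by an old
one would have character at most $|(2^\lambda)^\bV|$.
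\end{proof}

\section{Can a large continuum help?}
By Corollary \ref{kunen}, a positive answer to Kunen's question needs
$2^{\aleph_0}\geq\aleph_3$. In this section we look at what adding reals by a
ccc forcing does to $\gr_{\omega_1}$. The first observation shows that the
term $2^\mu$ cannot be dropped from Theorem \ref{formula}. We do not claim it
as new; it uses a simple form of the idea behind \cite{RaSh20}.

\begin{observation}
\label{cohen}
After adding $\aleph_\omega$ Cohen reals to a model of GCH we have
$\gr_{\omega_1}\leq\aleph_\omega<2^{\aleph_0}=2^{\aleph_1}=
\aleph_{\omega+1}$.
\end{observation}

\begin{proof}
The cardinal arithmetic is standard. Let $G$ be the generic filter and let
$G_n$ be its restriction to the first $\aleph_n$ coordinates. Suppose that
$A\subseteq\omega_1$ is uncountable and $\dot{A}\in\bV$ is a name for it. Let
$A_n\in\bV[G_n]$ be the set of those $\delta$ which are forced into $\dot{A}$
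by a member of $G_n$. Conditions are finite, so $A=\bigcup_{n<\omega}A_n$, and
some $A_n$ is uncountable. Therefore
$\bigcup_{n<\omega}([\omega_1]^{\aleph_1}\cap\bV[G_n])$ is a reaping family.
It has size at most $\aleph_\omega$.
\end{proof}

\begin{proposition}
\label{ccc}
Assume $\theta^{\aleph_0}=\theta$. If a ccc forcing notion forces
$2^{\aleph_0}>\theta$, then it forces $\gr_{\omega_1}>\theta$.
\end{proposition}

\begin{proof}
We work with the complete Boolean algebra $\bbB$ of the forcing, in its usual
order. Suppose that the conclusion fails. After restricting to a nonzero
element, we may assume that there are names $\dot{X}_\nu$ (for $\nu<\theta$)
which are forced to form a reaping family on $\omega_1$. By the ccc, any
$\theta$ elements of $\bbB$ lie in a complete subalgebra of size at most
$\theta^{\aleph_0}=\theta$.

\begin{claim}
\label{indep}
If $\bbC$ is a complete subalgebra of $\bbB$ and $|\bbC|\leq\theta$, then
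there is $u\in\bbB$ such that every nonzero $v\in\bbC$ is compatible with both
$u$ and $-u$.
\end{claim}

\begin{proof}[Proof of the Claim]
For $u\in\bbB$ let $\pi(u)$ be the least element of $\bbC$ above $u$, and put
$d(u)=\pi(u)\wedge\pi(-u)$. Every nonzero element of $\bbC$ below $d(u)$ is
compatible with both $u$ and $-u$.

Suppose that a nonzero $v\in\bbC$ is disjoint from all $d(u)$. Then $u\wedge
v=\pi(u)\wedge v\in\bbC$ for every $u\in\bbB$. So $\bbB$ has at most $\theta$
elements below $v$, and $v$ forces $2^{\aleph_0}\leq\theta$, contrary to our
assumption. It follows that there are a maximal antichain $\{v_i:i\in I\}$ of
$\bbC$ and elements $u_i\in\bbB$ with $v_i\leq d(u_i)$. Then $u=\bigvee_{i\in
I}(v_i\wedge u_i)$ is as required.
\end{proof}

Choose an increasing sequence $\langle\bbC_\alpha:\alpha<\omega_1\rangle$ of
complete subalgebras of size at most $\theta$, together with elements
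$u_\alpha$, so that
\begin{itemize}
\item $\|\delta\in\dot{X}_\nu\|\in\bbC_0$ for all $\delta<\omega_1$ and
  $\nu<\theta$,
\item $u_\alpha$ is given by Claim \ref{indep} for $\bbC_\alpha$, and
  $u_\alpha\in\bbC_{\alpha+1}$.
\end{itemize}
By the ccc, $\bbC=\bigcup_{\alpha<\omega_1}\bbC_\alpha$ is a complete
subalgebra. Let $\dot{A}$ be a name for a subset of $\omega_1$ with
$\|\delta\in\dot{A}\|=u_\delta$ for all $\delta$. For some $\nu<\theta$, one
of the values $\|\dot{X}_\nu\subseteq\dot{A}\|$ and
$\|\dot{X}_\nu\cap\dot{A}=\emptyset\|$ is nonzero; call it $v$. Both values
are computed from elements of $\bbC$, so $v\in\bbC_\alpha$ for some
$\alpha<\omega_1$. Since $\dot{X}_\nu$ is forced to be uncountable, there is
$\delta\geq\alpha$ such that $v'=v\wedge\|\delta\in\dot{X}_\nu\|$ is nonzero.
Then $v'\in\bbC_\delta$, and $v'\leq u_\delta$ or $v'\leq-u_\delta$. This
contradicts the choice of $u_\delta$.
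\end{proof}

\begin{conclusion}
In a ccc extension of a model of CH, if $\gr_{\omega_1}<\aleph_\omega$ then
$\gr_{\omega_1}=\gu_{\omega_1}=2^{\aleph_1}$.
\end{conclusion}

\begin{proof}
Suppose that $\gr_{\omega_1}=\aleph_n$ in the extension. The ground model
satisfies $\aleph_n^{\aleph_0}=\aleph_n$. Proposition \ref{ccc}, applied below
a suitable condition, shows that $2^{\aleph_0}\leq\aleph_n$ in the extension.
Now use Theorem \ref{formula}.
\end{proof}

The ground model here may have any value of $2^{\aleph_1}$, and by Observation
\ref{cohen} the bound $\aleph_\omega$ is optimal. The following cases are not
decided by our results.

\begin{problem}
\begin{enumerate}
\item Is $\gu_{\omega_1}<2^{\aleph_0}$ consistent? Is
  $\gr_{\omega_1}=\aleph_2<2^{\aleph_0}$ consistent?
\item Can $\gu_\lambda<2^\lambda$ hold at the least strongly inaccessible
  cardinal?
\end{enumerate}
\end{problem}

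\end{document}
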